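\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{oproblem}[theorem]{Open Problem}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{claimproof}{\noindent\emph{Proof.}\ }{\hfill$\rule{0.35em}{0.35em}$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathfrak{N}}

\begin{document}

\begin{abstract}
We prove that every affine plane which satisfies the little theorem of Pappus is a translation plane. Thus the little theorems of Pappus and of Desargues are equivalent, with no assumption of finiteness, order or topology.
\end{abstract}

\title[Little Pappus Implies Little Desargues]{Little Pappus Implies Little Desargues: On the Configuration Theorems of Affine Planes}
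\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The elementary theory of affine planes is organized around a chain of four configuration theorems: Pappus implies Desargues, Desargues implies little Desargues, and little Desargues implies little Pappus (see e.g. \cite{klingenberg}, \cite{mizar} and \cite{pickert}). The first three say that the plane has coordinates in a field, a skew field and a quasifield, respectively, and so the first two implications cannot be reversed. As far as we know, it has remained open whether the last one can. In this paper we show that it can.

The closest earlier work concerns finite planes, where Gleason \cite{gleason}, L\"uneburg \cite{lueneburg}, and Kegel and L\"uneburg \cite{kegel_lueneburg} obtained translations from the Fano and little Reidemeister conditions. Our starting point is theirs: a closure condition attaches a regular permutation group to any two parallel lines, and three parallel lines give a triple factorization $G = AB = BC = CA$. Under little Pappus the factors are abelian. A finite group with such a factorization is nilpotent \cite{kegel}, but Sysak's construction from radical rings shows that an infinite one need not be (see \cite{products}). So the finite methods do not carry over. For a recent account of the subject see \cite{banakh}, whose term \emph{Thomsen plane} we use for planes satisfying little Pappus.

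What replaces finiteness in our argument is the freedom to choose a fourth parallel line. If a certain commutator is non-trivial, then we pick the fourth line so that one of its permutations agrees with this commutator at a point. This leads to a product of three abelian groups with an abelian normal subgroup, on which it acts essentially by $2 \times 2$ matrices (Proposition \ref{matrices}), and from there to a contradiction (Theorem \ref{four_lines}). The only substantial results that we quote are It\^o's theorem and the facts on rings collected in Theorem \ref{ring_facts}.

Next we compare different directions. We colour each pair of parallel lines by the direction of a diagonal of an inscribed parallelogram. By Theorem \ref{four_lines} each colour defines an equivalence relation, and this forces the permutations given by any one direction to commute (Theorem \ref{webs}). We then find the translations, first when some parallelogram has intersecting diagonals (Lemma \ref{odd_case}) and then when none has (Lemma \ref{even_case}). Together these prove that every Thomsen plane is a translation plane (Theorem \ref{main}).

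\section{Thomsen Planes}

In this section we fix notation and express little Pappus in terms of permutations. A \emph{direction} of an affine plane is a class of parallel lines, and a \emph{strip} is a pair of distinct parallel lines. A \emph{translation} is a collineation which sends every line to a parallel line, and which is the identity or has no fixed point. The translations form a group. The plane is a \emph{translation plane} if this group is transitive on points, and this is equivalent to little Desargues (see e.g. \cite{pickert}).

\begin{definition}\label{thomsen}
An affine plane is a \emph{Thomsen plane} if for every strip $(g,h)$ and all points $P_1, P_2, P_3 \in g$ and $Q_1, Q_2, Q_3 \in h$,
\[ P_1Q_2 \parallel P_2Q_1 \;\text{ and }\; P_2Q_3 \parallel P_3Q_2 \;\;\Rightarrow\;\; P_1Q_3 \parallel P_3Q_1. \]
\end{definition}

If two of the points coincide, then the implication holds in any affine plane.

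\begin{quote}
{\bf Assumption: From now on we work in a fixed Thomsen plane.}
\end{quote}

Maps act on the right, $p^q = q^{-1}pq$ and $[p,q] = p^{-1}p^q$. Thus
\[ [pq,r] = [p,r]^q[q,r] \quad\text{and}\quad [p,qr] = [p,r][p,q]^r. \]
We will often use that a transitive abelian permutation group is regular and is its own centralizer in the symmetric group.

\begin{definition}
A \emph{frame} is a choice of two distinct directions, called \emph{vertical} and \emph{horizontal}. Given a frame, we use the following notation.
\begin{enumerate}[i)]
\item $X$ is the set of vertical lines, $Y$ is the set of horizontal lines, and $(x,y)$ is the common point of $x \in X$ and $y \in Y$.
\item $M$ is the set of non-vertical directions, and $e \in M$ is the horizontal one.
\item For $x, x' \in X$ and $m \in M$, $u_{xx'}(m)$ is the permutation of $Y$ which sends $y$ to $y'$ if $(x,y)$ and $(x',y')$ lie on a line of direction $m$.
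\item For $x \neq x'$, $A_{xx'} = \{ u_{xx'}(m) \mid m \in M \}$.
\end{enumerate}
\end{definition}

Clearly $u_{xx'}(e) = 1$ and $u_{xx'}(m)u_{x'x''}(m) = u_{xx''}(m)$. Given $y, y' \in Y$, the equation $yu_{xx'}(m) = y'$ has a unique solution $m$ when $x \neq x'$ are given. It has a unique solution $x$ when $x'$ and $m \neq e$ are given, and likewise a unique solution $x'$ when $x$ and $m \neq e$ are given.

\begin{lemma}\label{strip_group}
For $x \neq x'$, $A_{xx'}$ is a regular abelian group.
\end{lemma}

\begin{proof}
Let $p, q \in A_{xx'}$ and $y \in Y$. Apply Definition \ref{thomsen} to
\begin{align*}
P_1 &= (x,y), & P_2 &= (x,yq), & P_3 &= (x,yp), \\
Q_1 &= (x',yqp), & Q_2 &= (x',yp), & Q_3 &= (x',yq).
\end{align*}
The conclusion says that $ypq = yqp$. So the transitive set $A_{xx'}$ generates an abelian group, which is regular and therefore equal to $A_{xx'}$.
\end{proof}

A parallelogram is \emph{inscribed} in the strip $(g,h)$ if $g$ and $h$ are two of its sides. Every parallelogram is inscribed in two strips, and this is what relates different frames.

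\begin{lemma}\label{parallelogram}
Suppose that two parallelograms are inscribed in the same strip, that their remaining sides have the same direction, and that each has a diagonal of direction $t$. Then their second diagonals have the same direction $s$. In the frame where the strip is $(x,x')$ and the remaining sides are horizontal, $s$ is determined by $u_{xx'}(s) = u_{xx'}(t)^{-1}$.
\end{lemma}

\begin{proof}
If the first diagonal joins $(x,y)$ to $(x',y')$, then the second joins $(x,y')$ to $(x',y)$. So it has direction $s$ if and only if $u_{xx'}(t)u_{xx'}(s)$ fixes $y$. Now use Lemma \ref{strip_group}.
\end{proof}

\begin{corollary}\label{sliding}
Let $x \neq x'$ and $t \neq e$. If $u_{xx'}(t)$ and $u_{x'x''}(t)$ agree at some $y \in Y$, then there is $s \in M$ such that $u_{xx'}(s) = u_{xx'}(t)^{-1}$ and $u_{x'x''}(s) = u_{x'x''}(t)^{-1}$.
\end{corollary}

\begin{proof}
Let $y' = yu_{xx'}(t)$. The parallelograms with sides $x, x', y, y'$ and $x', x'', y, y'$ are both inscribed in $(y,y')$, so their second diagonals have the same direction $s$. Now apply the last part of Lemma \ref{parallelogram} to $(x,x')$ and $(x',x'')$.
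\end{proof}

\section{Products of Abelian Groups}

This section contains the algebra needed in Section \ref{sec_four}. We write $G'$ for the derived subgroup of $G$.

\begin{definition}
Let $a: M \to A$ and $b: M \to B$ be maps onto abelian subgroups of some group. We say that $a$ and $b$ are \emph{linked} if $AB = BA$ and
\begin{equation}\label{symmetry}
[a(m), b(m')] = [a(m'), b(m)] \quad \text{for all } m, m' \in M.
\end{equation}
\end{definition}

This relation is symmetric in $a$ and $b$, and it is preserved by homomorphisms.

\begin{example}\label{three_lines}
Let $x_0, x_1, x_2 \in X$ be distinct, $a(m) = u_{x_1x_0}(m)$ and $b(m) = u_{x_2x_0}(m)$. Then $a$ and $b$ are linked. Indeed, the permutations $a(m)b(m)^{-1}$ form the abelian group $A_{x_1x_2}$. So for all $m, m'$ there is $m''$ such that, with the obvious abbreviations,
\[ ab^{-1}a'b'^{-1} = a'b'^{-1}ab^{-1} = a''b''^{-1}. \]
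It follows that $b^{-1}a' \in AB$, whence $AB = BA$. Multiplying the first equality by $(aa')^{-1}$ on the left and by $bb'$ on the right gives (\ref{symmetry}).
\end{example}

For an element $p$ and a group $B$, we denote by $[p,B]$ the \emph{set} $\{ [p,\beta] \mid \beta \in B \}$.

\begin{lemma}\label{pairs}
Let $a$ and $b$ be linked, and $G = AB$.
\begin{enumerate}[i)]
\item $G'$ is abelian.
\item For $\beta \in B$ and $g \in G$ there is $\beta' \in B$ such that $[p,\beta]^g = [p,\beta']$ for all $p \in G$.
\item The functions $p \mapsto [p,\beta]$ on $G$, for $\beta \in B$, form a group under pointwise multiplication.
\item $[p,B]$ is a normal subgroup of $G$ for every $p \in G$, and $[a(m),B] = [b(m),A]$. The conjugacy class in $G$ of $\alpha \in A$ is $\alpha[\alpha,B]$.
\item $[[p,\beta],\beta'] = [[p,\beta'],\beta]$ for all $p \in G$ and $\beta, \beta' \in B$.
\end{enumerate}
\end{lemma}

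\begin{proof}
Item i) is It\^o's theorem \cite{ito}, which holds for any product of two abelian subgroups.

We prove ii). Since $[\beta_0\alpha,\beta] = [\alpha,\beta]$ for $\beta_0 \in B$, we can assume that $p = a(m') \in A$. We can also assume that $g \in A \cup B$. If $g \in A$, write $\beta^g = \alpha\beta'$ with $\alpha \in A$ and $\beta' \in B$. Then $[p,\beta]^g = [p,\alpha\beta'] = [p,\beta']$. If $g \in B$, let $\beta = b(m)$ and write $a(m)^g = \beta_0a(m'')$ with $\beta_0 \in B$. By (\ref{symmetry}),
\[ [p,\beta]^g = [a(m),b(m')]^g = [a(m''),b(m')] = [p,b(m'')], \]
and $m''$ does not depend on $p$.

Item iii) follows from ii) and the identity $[p,\beta_1]^{-1}[p,\beta\beta_1] = [p,\beta]^{\beta_1}$. Item iv) follows from ii), iii) and (\ref{symmetry}). For v), note that $[p,\beta\beta'] = [p,\beta'][p,\beta][[p,\beta],\beta']$, and use i) and $\beta\beta' = \beta'\beta$.
\end{proof}

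\begin{lemma}\label{nakayama}
Suppose in addition that $A$ and $B$ are transitive groups of permutations of a set $Y$.
\begin{enumerate}[i)]
\item If $1 \neq \alpha \in A$, then $y\alpha \notin y[\alpha,B]$ for every $y \in Y$. In particular $\alpha \notin [\alpha,B]$.
\item $A \cap G'$ is normal in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $\alpha[\alpha,B]$ are conjugate to $\alpha$, so they have no fixed point. This gives i). An element of $A \cap G'$ centralizes the normal subgroup $AG'$. Hence its conjugates centralize $A$, and so they lie in $A$.
\end{proof}

We now let these groups act on modules. If $H$ is a group of units of a ring, then $\Z[H]$ denotes the subring generated by $H$. The next proof adapts Dedekind's argument for the independence of characters.

\begin{lemma}\label{prime}
Let $a$ and $b$ be linked, and suppose that $G = AB$ is a group of units of a prime ring $Q = \Z[G]$. If $R = \{ \alpha - 1 \mid \alpha \in A \}$ is an additive subgroup of $Q$, then $Q$ is commutative.
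\end{lemma}

\begin{proof}
Note that $R$ is closed under multiplication. Call an additive subgroup $I$ of $Q$ \emph{invariant} if it is closed under conjugation by $G$. In this case $IQ = QI$, and so a non-zero invariant subgroup has zero annihilator on both sides.

\begin{claim}\label{centralizes}
$A$ centralizes every abelian group $N$ such that $G' \leq N \leq G$.
\end{claim}

\begin{claimproof}
For $\alpha \in A$, let $I(\alpha)$ be the additive group generated by the elements $\nu^\alpha - \nu$, for $\nu \in N$. It is invariant, because $G$ acts on $N$ through an abelian group. Let $r_1, r_2 \in R$, $r_3 = r_1 + r_2$ and $\alpha_i = 1 + r_i$. Then $\alpha_1 + \alpha_2 - \alpha_3 = 1$. For $\nu_i \in N$, the additive map $q \mapsto \nu_i q - q\nu_i^{\alpha_i}$ sends $\alpha c$ to $\alpha(\nu_i^{\alpha} - \nu_i^{\alpha_i})c$, whenever $\alpha \in A$ and $c \in \Z[N]$. Applying these maps for $i = 1,2,3$ to our equation, we get
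\[ 0 = (\nu_1 - \nu_1^{\alpha_1})(\nu_2 - \nu_2^{\alpha_2})(\nu_3 - \nu_3^{\alpha_3}). \]
So some $I(\alpha_i)$ is zero. That is, the subgroup $R_0$ of the elements of $R$ which commute with $N$ contains one of $r_1, r_2, r_1 + r_2$. Hence $R_0$ has index at most $2$ in $R$.

Suppose that $\alpha \in A$ does not centralize $N$, and let $r \in R_0$. Then $\alpha(1+r)$ does not centralize $N$ either, so $\alpha r = \alpha(1+r) - \alpha \in R_0$. This gives $I(\alpha)r = 0$, i.e. $r = 0$. Thus $|A| = |R| = 2$, and $Q$ has characteristic $2$. For $\beta \in B$, the normal subgroup $[\beta,A]$ has at most two elements. So each $k \in [\beta,A]$ is central and satisfies $(k-1)^2 = 0$, whence $k = 1$. Then $G$ is abelian, a contradiction.
\end{claimproof}

In particular the ring $\Lambda = \Z[AG']$ is commutative. By Lemma \ref{pairs}, the functions $f_\beta: \alpha \mapsto [\alpha,\beta]$ on $A$, for $\beta \in B$, form a group $\Phi$. Its order is the index of $C_B(A)$ in $B$.

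\smallskip\noindent
{\bf Case A.} $|\Phi| \leq 3$. By Lemma \ref{pairs} ii), the group $B/C_B(A)$ acts on $\Phi$ by automorphisms, by conjugating the values. The two groups have the same order, which is $1$, $2$ or $3$, so the action is trivial. Thus $B$ centralizes $G'$. By the claim, $A$ centralizes $\langle G', \beta \rangle$ for every $\beta \in B$, and so $G$ is abelian.

\smallskip\noindent
{\bf Case B.} $|\Phi| \geq 4$. Choose $\beta_0 = 1, \beta_1, \beta_2, \beta_3$ such that the $f_{\beta_i}$ are distinct and $f_{\beta_3} = f_{\beta_1}f_{\beta_2}$. For $r \in R$, write $r_i = r^{\beta_i} \in \Lambda$. Then
\begin{equation}\label{quadratic}
(1 + r_1)(1 + r_2) = (1 + r_0)(1 + r_3) \quad \text{for all } r \in R.
\end{equation}
Suppose that $c_0, \dots, c_3 \in \Lambda$ and $\sum_i c_ir_i = 0$ for all $r \in R$. We show that every term vanishes. Replacing $r$ with $rq$, for $q \in R$, and subtracting $q_j$ times the original relation, we see that the coefficients $c_i(q_i - q_j)$ have the same property. Doing this for the three indices $j \neq i$, we get $c_ir_i\prod_{j \neq i} I_{ij} = 0$, where $I_{ij}$ is the ideal of $\Lambda$ generated by all the $q_i - q_j$. This ideal is also generated by the elements $k - 1$, for $k$ in the non-trivial normal subgroup $[\beta_i\beta_j^{-1},A]$. So it is non-zero and invariant, and $c_ir_i = 0$.

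Now, (\ref{quadratic}) for $r$, $s$ and $r+s$ gives $s_2r_1 + s_1r_2 - s_3r_0 - s_0r_3 = 0$. Hence $s_2r_1 = s_3r_0 = 0$ for all $r, s \in R$. Then (\ref{quadratic}) reads $r_1 + r_2 - r_0 - r_3 = 0$, and so $R = 0$. This contradicts $|\Phi| \geq 4$.
\end{proof}

We need the following standard facts. Let $s_4 = \sum_{\pi} \mathrm{sgn}(\pi)z_{1\pi}z_{2\pi}z_{3\pi}z_{4\pi}$ be the standard polynomial of degree $4$.

\begin{theorem}\label{ring_facts}
\begin{enumerate}[i)]
\item The intersection of the prime ideals of a ring is a nil ideal. A nil ideal annihilates every simple module.
\item (Martindale \cite{martindale}) Every prime ring $Q$ is a subring of an algebra over a field $C$, in such a way that any $p, q \in Q$ satisfying $psq = qsp$ for all $s \in Q$ are linearly dependent over $C$.
\item (Amitsur--Levitzki) The $2 \times 2$ matrices over a field satisfy $s_4 = 0$.
\item (Kaplansky \cite{kaplansky}) A primitive ring satisfying $s_4 = 0$ is a division ring or the ring of $2 \times 2$ matrices over a field.
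\end{enumerate}
\end{theorem}

\begin{proof}
See e.g. \cite{rowen}. In ii), $C$ is the extended centroid of $Q$.
\end{proof}

\begin{proposition}\label{matrices}
Let $a$, $b$ and $d$ be pairwise linked, with images $A$, $B$ and $D$. Let $W \leq AD$ be an abelian normal subgroup of the group $P = ABD$. Let $S$ be the ring of endomorphisms of $W$ generated by the conjugation action of $P$, and let $\N$ be the intersection of its prime ideals.
\begin{enumerate}[i)]
\item If $G$ is one of $AB$, $AD$, $BD$, and $\nu, \nu' \in G'$, then $(\nu - 1)(\nu' - 1) \in \N$.
\item $S/\N$ satisfies $s_4 = 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $g \in AD$, the endomorphism $g - 1$ is $w \mapsto [w,g]$. Its image lies in $(AD)'$, on which $AD$ acts through the abelian group $AD/(AD)'$. This proves i) for $G = AD$. It is enough to prove the other assertions in an arbitrary prime quotient $Q$ of $S$, and we work there.

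Let $E \in \{A, D\}$ and $R_E = \{ \varepsilon - 1 \mid \varepsilon \in E \}$. By Lemma \ref{pairs} ii) and iii) applied to $AD$, the set $R_E$ is an additive group, and $R_Eg \subseteq R_E$ for all $g \in AD$. Since $P = ADB$, the additive group
\[ I = \Z[B]R_E\Z[B] \]
is both an ideal of $\Z[EB]$ and a right ideal of $Q$. Let $J$ be its left annihilator in $\Z[EB]$, which is an ideal of $\Z[EB]$.

We show that $\Z[EB]/J$ is commutative. This is trivial if $I = 0$. Otherwise, let $J_1, J_2$ be ideals of $\Z[EB]$ with $J_1J_2 \subseteq J$. Then $J_1I$ and $J_2I$ are right ideals of $Q$ with product zero, so one of them is zero. Thus $\Z[EB]/J$ is prime, and Lemma \ref{prime} applies. The ring $\Z[EB]/I$ is commutative too, being generated by $B$. Hence $(\nu - 1)(\nu' - 1) \in JI = 0$ for $\nu, \nu' \in (EB)'$, which proves i).

For $r, r' \in R_E$, $g \in AD$ and $\beta \in B$ we have
\[ rg\beta r' = \beta rgr' = \beta rr'g. \]
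The first equality holds because $rg$ and $\beta$ commute modulo $J$, and the second by the first paragraph of the proof. As $rr' = r'r$ and $B$ is abelian, it follows that $psq = qsp$ for all $p, q \in \Z[B]R_E$ and $s \in Q$. By Theorem \ref{ring_facts} ii), $\Z[B]R_E$ spans a $C$-space of dimension at most $1$.

Finally, $R_A + R_D$ is a left ideal of $\Z[AD]$, because $R_AR_D \subseteq R_A$ and $R_DR_A \subseteq R_D$. Since $P = BAD$, it follows that $\Z[B](R_A + R_D)$ is a left ideal of $Q$. If it is zero, then $Q = \Z[B]$ is commutative. If not, then the prime ring $Q$ acts faithfully on its $C$-span, which has dimension at most $2$. In both cases $Q$ satisfies $s_4 = 0$.
\end{proof}

\section{Four Parallel Lines}\label{sec_four}

We now come to the main step of the proof. Its statement concerns three parallel lines, and the fourth one is chosen in the course of the argument.

\begin{theorem}\label{four_lines}
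Let $a$ and $b$ be as in Example \ref{three_lines}, with images $A$ and $B$, and let $t \in M$. If $[a(t),b(t)] \in A$, then $[a(t),b(t)] = 1$.
\end{theorem}

\begin{proof}
Suppose that $1 \neq n = [a(t),b(t)] \in A$. Then $t \neq e$. Fix $o \in Y$, and let $x_3$ be the vertical line such that $ou_{x_3x_0}(t) = on$. Since $on \neq o$, we have $x_3 \neq x_0$. Since $n \in [a(t),B] = [b(t),A]$, Lemma \ref{nakayama} i) gives $x_3 \neq x_1, x_2$. Let $d(m) = u_{x_3x_0}(m)$ and $D = A_{x_3x_0}$. The three maps are pairwise linked, and $P = ABD$ is a group. For the rest of the proof $a, b, d$ stand for $a(t), b(t), d(t)$. Thus
\begin{equation}\label{data}
n = [a,b] \in A, \quad od = on \neq o, \quad [a,D] = [d,A], \quad [b,D] = [d,B].
\end{equation}

From here on we use only these facts and the transitivity of $A$, $B$ and $D$. By Zorn's Lemma there is a $P$-invariant equivalence relation on $Y$ which is maximal among those not containing $(o,od)$. We replace $Y$ with the quotient and all the groups with their images. So now every $P$-invariant equivalence relation other than equality contains $(o,od)$. Applying this to the orbits of a normal subgroup, and using Lemma \ref{nakayama} i), we get:
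\begin{equation}\label{small}
\text{a normal subgroup of $P$ contained in $[d,A]$ or in $[d,B]$ is trivial.}
\end{equation}
Call \emph{blocks} the classes of the least $P$-invariant equivalence relation containing $(o,od)$, and let $K$ be the kernel of the action of $P$ on blocks. An element of $A$ or $D$ which fixes one block fixes all of them, so $n, d \in K$.

By Lemma \ref{nakayama} ii), the conjugates of $n$ under $AB$ lie in $A$. So the normal closure of $n$ in $P$ lies in the metabelian group $AD$. Let $W$ be the last non-trivial term of the derived series of this normal closure. Then $W \leq K \cap AD$ is an abelian normal subgroup of $P$, and its orbits are the blocks. Let $S$ and $\N$ be as in Proposition \ref{matrices}.

Given a block $U$ and a point $y \in U$, we identify $U$ with $W/W_y$, written additively. It is a module for the stabilizer $P_y$. This module is simple, because a submodule $W_1/W_y$ is the orbit of $y$ under the group $W_1P_y$, and hence a class of a $P$-invariant equivalence relation. An element $p \in K$ lies in $P_yW$, so it acts on $U$ as an affine map, whose linear part is induced by conjugation by $p$. We write this linear part as $1 + \lambda_p$. Let $\Sigma$ be the group of those $p \in K$ which agree on each block with some element of $W$, i.e. such that $\lambda_p = 0$ on every block. Then $\Sigma$ is an abelian normal subgroup of $P$ containing $W$.

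\begin{claim}\label{semisimple}
Let $p = \delta z \in K$, where $\delta \in D$ and the image of $z \in P$ in $S/\N$ is central. Then $U\lambda_p^2 = U\lambda_p$ for every block $U$.
\end{claim}

\begin{claimproof}
Let $S_y$ be the subring of $S$ generated by $P_y$. The nil ideal $\N \cap S_y$ annihilates $U$. By Proposition \ref{matrices} ii) and Theorem \ref{ring_facts} iv), either $S_y$ acts on $U$ as a division ring, or $U$ is a $2$-dimensional vector space on which $S_y$ acts as the full matrix ring. So the claim can fail only in the second case, with $\lambda = \lambda_p$ nilpotent of rank $1$.

Let $h \in (AD)_y \cup (BD)_y$. Then $[p,h]$ and $[\delta,h]$ are congruent modulo $\N$. By Proposition \ref{matrices} i), the linear part $(1 - \lambda)(1 + \lambda^h)$ of $[p,h]$ is unipotent. Taking traces we get $\mathrm{tr}(\lambda\lambda^h) = 0$, which means that $\lambda$ and $\lambda^h$ have the same image. Thus $h$ preserves the line $U\lambda$. But $AD = (AD)_yD$, so $P = (AD)_yDB$ and $P_y = (AD)_y(BD)_y$. This contradicts the simplicity of $U$.
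\end{claimproof}

Let $D_0 = D \cap K$. This group is regular on each block. The next claim uses the familiar relation between regular abelian groups of affine maps and radical rings \cite{caranti}.

\begin{claim}\label{D_0}
$D_0 \leq \Sigma$.
\end{claim}

\begin{claimproof}
Let $U$ be a block. For $u \in U$, write the element of $D_0$ sending $0$ to $u$ as $v \mapsto v + u + vL(u)$. Since $D_0$ is abelian, the maps $L(u)$ commute and $vL(u) = uL(v)$. In particular $L$ is additive. Fix $u$ and let $\lambda = L(u)$. Then
\[ v\lambda^2 = uL(v)\lambda = (u\lambda)L(v) \quad \text{for all } v \in U. \]
By Claim \ref{semisimple} there is $v$ such that $u\lambda = v\lambda^2$. For this $v$, the bijection $1 + L(-v)$ sends $u\lambda$ to $0$. So $u\lambda = 0$, and then $U\lambda = U\lambda^2 = 0$.
\end{claimproof}

\begin{claim}\label{central}
The images of $a$ and $b$ in $S/\N$ are central.
\end{claim}

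\begin{claimproof}
As $d \in \Sigma$, by (\ref{data}) the groups $[a,D]$ and $[b,D]$ lie in $\Sigma$, and so they centralize $W$. Thus in $S$ both $a$ and $b$ commute with $D$. If $\beta \in B$, $\delta \in D$ and $\beta^\delta = \delta'\beta'$ with $\delta' \in D$ and $\beta' \in B$, then in $S$ we have $[a,\beta]^\delta = [a,\delta'\beta'] = [a,\beta']$. So the image in $S$ of the group $[a,B] = [b,A]$ is normalized by $P$. By Proposition \ref{matrices} i), the elements $k - 1$, for $k \in [a,B]$, generate an ideal whose square lies in $\N$. Hence they lie in $\N$. So, modulo $\N$, $a$ commutes with $B$ and $b$ commutes with $A$.
\end{claimproof}

\begin{claim}\label{in_DSigma}
There are $\delta_1, \delta_2 \in D$ such that $a \in \delta_1\Sigma$ and $b \in \delta_2\Sigma$.
\end{claim}

\begin{claimproof}
We deal with $a$; for $b$, replace $A$ with $B$. On the set of blocks $a$ commutes with the transitive abelian group $D$. So $a = \delta_1p$ with $\delta_1 \in D$ and $p \in K$. For $\delta \in D_0$, let
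\[ \delta\varphi = [\delta,a] = [\delta,p]. \]
If $\delta' \in D$, then $[[a,\delta],\delta'] = [[a,\delta'],\delta] = 1$, by Lemma \ref{pairs} v) and because $\Sigma$ is abelian. Hence $\varphi$ maps $D_0$ into $D_0$. By Claim \ref{D_0} we can identify $D_0$ with any block $U$, and then $\varphi$ becomes $\lambda_p$. So $D_0\varphi^2 = D_0\varphi$, by Claims \ref{semisimple} and \ref{central}. For $\delta = d(m) \in D_0$, (\ref{symmetry}) and Lemma \ref{pairs} v) give
\[ \delta\varphi^2 = [[d(m),a],a] = [[d,a(m)],a] = [d\varphi,a(m)]. \]
Thus $d\varphi \in D_0\varphi = D_0\varphi^2 \subseteq [d\varphi,A]$. By Lemma \ref{nakayama} i) we have $d\varphi = 1$, and then $D_0\varphi = 1$. So $\lambda_p = 0$ on every block.
\end{claimproof}

We can now conclude. Let $L = \{ [d,k] \mid k \in [a,B] \}$. Since $d \in \Sigma$, the commutator $[d,k]$ depends only on the coset $k\Sigma$. So Claim \ref{in_DSigma} and the equality $[a,B] = [b,A]$ give
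\[ L = \{ [d,k] \mid k \in [\delta_2,A] \} = \{ [d,k] \mid k \in [\delta_1,B] \}. \]
The map $k \mapsto [d,k]$ is an endomorphism of the abelian group $(AD)'$ which commutes with the action of $AD$. So the first description shows that $L$ is a normal subgroup of $AD$, and by Lemma \ref{pairs} iv) it is contained in $[d,A]$. In the same way the second description shows that $L$ is normal in $BD$. By (\ref{small}), $L = 1$.

By Claim \ref{in_DSigma}, $d$ commutes with $a$ and $b$. As $L = 1$, it commutes with all their conjugates under $AB$. Equivalently, $a$ and $b$ commute with all the conjugates of $d$ under $AB$, and so they centralize $[d,A]$ and $[d,B]$. Now let $\delta \in D$. By (\ref{data}), $a^\delta = ak_1$ and $b^\delta = bk_2$, where $k_1, k_2 \in \Sigma$ commute with $a$, with $b$ and with each other. Hence $n^\delta = n$. Therefore $n \in D$, and so $d = n \in A$.

It follows that $[d,A] = 1$. Also, $[d,B]$ is normal in both $AB$ and $BD$, so it is trivial by (\ref{small}). By (\ref{data}), $a$ and $b$ centralize $D$. Thus they lie in $D$ and $n = 1$, a contradiction.
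\end{proof}

\begin{corollary}\label{transitivity}
Let $x, x', x'' \in X$ be distinct, $p = u_{xx'}(t)$ and $q = u_{x'x''}(t)$. Suppose that $u_{xx'}(s) = p^{-1}$ and $u_{x'x''}(s) = q^{-1}$ for some $s \in M$. Then $pq = qp$ and $u_{xx''}(s) = u_{xx''}(t)^{-1}$.
\end{corollary}

\begin{proof}
Let $(x_0,x_1,x_2) = (x'',x,x')$, so that $a(t) = pq$ and $b(t) = q$. Then $[p,q] = a(s)a(t)$ lies in $A \cap (AB)'$. By Lemma \ref{nakayama} ii), so does $[a(t),b(t)] = [p,q]^q$. By Theorem \ref{four_lines}, $[p,q] = 1$.
\end{proof}

\section{Colouring the Strips}

In this section we fix a frame and a direction $t \in M - \{e\}$. Our aim is to show that the group $T_t$ generated by the permutations $u_{xx'}(t)$, for $x, x' \in X$, is abelian.

\begin{definition}
Let $y, y' \in Y$ be distinct. Inscribe in $(y,y')$ a parallelogram whose remaining sides have direction $t$ and which has a vertical diagonal. The \emph{colour} $c(y,y') = c(y',y)$ is the direction of its second diagonal.
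\end{definition}

This is well defined by Lemma \ref{parallelogram}. Let $\ell(x,y)$ be the line of direction $t$ through $(x,y)$, and let $w_{yy'}$ be the permutation $\ell(x,y) \mapsto \ell(x,y')$ of the lines of direction $t$.

\begin{lemma}\label{colours}
\begin{enumerate}[i)]
\item $T_t$ preserves colours.
\item If $y, y', y''$ are distinct and $c(y,y') = c(y',y'')$, then $c(y,y'')$ is the same colour, and $w_{yy'}$ commutes with $w_{y'y''}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For i), let $u = u_{xx'}(t)$, $\ell = \ell(x,y)$ and $\ell' = \ell(x,y')$. The parallelograms with sides $\ell, \ell', y, y'$ and $\ell, \ell', yu, y'u$ have the diagonals $x$ and $x'$, respectively. Both are inscribed in $(\ell,\ell')$, so $c(y,y') = c(yu,y'u)$ by Lemma \ref{parallelogram}.

For ii), pass to the frame in which the lines of $Y$ are vertical and $t$ is horizontal. There $w_{yy'}$ is the permutation given by the old vertical direction. By Lemma \ref{parallelogram}, $c(y,y')$ is the direction which gives its inverse. So ii) is Corollary \ref{transitivity}.
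\end{proof}

\begin{theorem}\label{webs}
$T_t$ is a regular abelian group.
\end{theorem}

\begin{proof}
$T_t$ is transitive, so it is enough to show that it is abelian.

\smallskip\noindent
{\bf Case A.} Only one colour occurs. Fix $o \in Y$. By Lemma \ref{colours} ii) the permutations $w_{oy}$ commute. They are sharply transitive, so $y \mapsto w_{oy}$ is a bijection from $Y$ onto a regular abelian group. Now $yu_{xx'}(t) = y'$ means that $\ell(x,o)w_{oy} = \ell(x',o)w_{oy'}$. So under this bijection each $u_{xx'}(t)$ becomes multiplication by a fixed element, and $T_t$ is abelian.

\smallskip\noindent
{\bf Case B.} At least two colours occur. By Lemma \ref{colours} ii), each colour defines an equivalence relation on $Y$. None of these has only one class, and classes of different colours share at most one element.

\begin{claim}\label{frobenius}
If $h \in T_t$ fixes two distinct elements $y, y' \in Y$, then $h = 1$.
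\end{claim}

\begin{claimproof}
Let $\Gamma$ be the class containing $y$ and $y'$, and let $z \notin \Gamma$. Then $c(y,z) \neq c(y',z)$. If $zh \neq z$, then by Lemma \ref{colours} the colour $c(z,zh)$ is equal to both, which is absurd. So $h$ fixes every element outside $\Gamma$. The same argument for the pair $y, z$ shows that $h$ fixes $\Gamma - \{y\}$ pointwise.
\end{claimproof}

\begin{claim}\label{constant}
Let $x \neq x'$ and $p = u_{xx'}(t)$. Then $c(y,yp)$ does not depend on $y$.
\end{claim}

\begin{claimproof}
Fix $o \in Y$ and choose $x''$ such that $q = u_{x'x''}(t)$ agrees with $p$ at $o$. Then $p$ and $q$ commute. This is clear if $x'' = x$, and otherwise it follows from Corollaries \ref{sliding} and \ref{transitivity}. So $pq^{-1}$ fixes $o$ and $op$, and $p = q$ by Claim \ref{frobenius}.

For every $y$, the points $(x,y)$, $(x',y)$, $(x'',yp)$, $(x',yp)$ now form a parallelogram as in the definition of $c(y,yp)$. Its second diagonal joins $(x,y)$ to $(x'',yp)$. If $x'' = x$, then this diagonal is always vertical. Otherwise, $p$ centralizes $A_{xx'}$ and $A_{x'x''}$, and hence also $A_{xx''}$. So $p = u_{xx''}(m)$ for some $m$, and the diagonal always has direction $m$.
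\end{claimproof}

Call this value the colour of $p$. Let $p$ and $q$ be non-trivial generators of $T_t$ with different colours, and let $y \in Y$. By Claim \ref{constant} and Lemma \ref{colours} i), both $ypq$ and $yqp$ are joined to $yq$ by the colour of $p$, and to $yp$ by the colour of $q$. Hence $ypq = yqp$.

Finally, fix $x_0$. The permutations $u_{xx_0}(t)$ generate $T_t$, and every colour is the colour of one of them. Suppose that $p = u_{x_1x_0}(t)$ and $q = u_{x_2x_0}(t)$ have the same colour, and choose $r = u_{x_3x_0}(t)$ of a different colour. Then $qr^{-1} = u_{x_2x_3}(t)$ does not have the colour of $q$, since otherwise $r$ would. So $p$ commutes with $r$ and with $qr^{-1}$, and hence with $q$.
\end{proof}

\section{Finding the Translations}

We now use Theorem \ref{webs} to produce translations. If $\pi \in A_{x_1x_0}$ centralizes $A_{xx_0}$ for every $x \neq x_0$, then it commutes with every $u_{xx'}(m)$. So $(x,y) \mapsto (x,y\pi)$ is a translation, and we say that $\pi$ \emph{gives a translation}. If every element of some $A_{xx'}$ gives a translation, then the translations are transitive on each vertical line. If this happens for two choices of the vertical direction, then the plane is a translation plane.

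\begin{lemma}\label{squares}
Let $a$ and $b$ be as in Example \ref{three_lines}. Then $[a(m),b(m')]^2 = 1$ for all $m, m' \in M$. Furthermore, the square of any $u_{xx'}(m)$ gives a translation.
\end{lemma}

\begin{proof}
Write $a, b, a', b'$ for the values at $m$ and $m'$, and let $k = [a,b'] = [a',b]$. By Theorem \ref{webs}, $[a,b] = [a',b'] = 1$. By Lemma \ref{pairs} v), $[[b,a'],a] = [[b,a],a'] = 1$. So $k$ commutes with $a$, and in the same way with $a'$. Choose $m''$ with $a(m'') = aa'$, and let $b'' = b(m'')$. By Theorem \ref{webs} and (\ref{symmetry}),
\[ 1 = [aa',b''] = [a,b'']^{a'}[a',b''] = [aa',b]^{a'}[aa',b'] = k^2. \]
Hence $[a^2,b'] = k^ak = 1$. Since $x_2$ and $m'$ are arbitrary, $a^2$ gives a translation.
\end{proof}

\begin{lemma}\label{odd_case}
If some parallelogram has intersecting diagonals, then the plane is a translation plane.
\end{lemma}

\begin{proof}
By Lemma \ref{parallelogram}, in some frame there is $p = u_{xx'}(t)$ with $p^2 \neq 1$. By Theorem \ref{webs} there is $x''$ with $u_{x'x''}(t) = p$, and $x'' \neq x$. Let $s$ be as in Corollary \ref{sliding}. Then $s \neq t$, so
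\[ p^{-2} = u_{xx''}(s) \neq u_{xx''}(t) = p^2. \]
By Lemma \ref{squares}, $p^2$ gives a translation $\tau$, and we have just seen that $\tau^2 \neq 1$.

Now take any frame in which the lines fixed by $\tau$ are horizontal, and let $x \in X$. Then $x$, $x\tau$, $x\tau^2$ are distinct, and $u_{x\tau,x\tau^2}(m) = u_{x,x\tau}(m)$ for every $m$. Hence $u_{x,x\tau^2}(m) = u_{x,x\tau}(m)^2$. By Lemma \ref{squares}, every element of $A_{x,x\tau^2}$ gives a translation. There are at least two choices for the vertical direction, so we are done.
\end{proof}

\begin{lemma}\label{even_case}
If every parallelogram has parallel diagonals, then the plane is a translation plane.
\end{lemma}

\begin{proof}
By Lemma \ref{parallelogram}, $u_{xx'}(m)^2 = 1$ in every frame. Fix any frame, let $x_0, x_1, x_2, a, b$ be as in Example \ref{three_lines}, and let $G = AB$. It is enough to show that $G$ is abelian. We identify $Y$ with the set of points of $x_0$, so that we can vary the horizontal direction. Taking $m$ as horizontal replaces $a(z)$ and $b(z)$ with $a(m)a(z)$ and $b(m)b(z)$, and so it does not change $A$, $B$ and $G$.

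Let $m, m' \in M$ be distinct. Choose points $P_i \in x_i$, for $i = 0,1,2$, such that $P_0P_1$ has direction $m$ and $P_0P_2$ has direction $m'$. Complete them to a parallelogram $P_0P_1P_3P_2$, and let $F(m,m')$ be the vertical line through $P_3$. Given $x_3 \in X$, we write $d(z) = u_{x_3x_0}(z)$.

\begin{claim}\label{formula}
$F$ is well defined and symmetric. We have $F(e,m) = x_3$ if and only if $d(m) = a(m)b(m)$. If $F(e,m) = F(z,m) = x_3$, then
\[ d(z) = a(z)b(z)[a(z),b(m)]. \]
\end{claim}

\begin{claimproof}
Let $P_0 = (x_0,y)$. The fourth vertex in the construction of $F(z,m)$ lies on $x_3$ if and only if
\begin{equation}\label{vertex}
y\,a(z)\,a(m)d(m) = y\,b(m)\,b(z)d(z).
\end{equation}
For the pair $(e,m)$, and also for the pair $(m,e)$, this says that $d(m) = a(m)b(m)$, because $T_m$ is regular and abelian. This condition does not depend on $y$. Any direction in $M$ can be taken as horizontal, so $F$ is well defined and symmetric. Under the last hypothesis (\ref{vertex}) holds for all $y$, and $a(m)d(m) = b(m)$. So $d(z) = b(z)b(m)a(z)b(m)$, as required.
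\end{claimproof}

\begin{claim}\label{invariance}
Let $m \neq e$. If $oa(z) \in o[a(m),B]$ for some $o \in Y$, then $z \neq m$ and $F(z,m) = F(e,m)$.
\end{claim}

\begin{claimproof}
We have $z \neq m$ by Lemma \ref{nakayama} i). Use coordinates in which $m$ is horizontal, keeping the meaning of $a$. For $y \neq y'$, complete the triangle $(x_0,y)$, $(x_1,y')$, $(x_2,y)$ to a parallelogram. Since diagonals are parallel, the fourth vertex does not depend on which vertex is opposite to it. Let $f(y,y')$ be the vertical line through it. Then
\[ f(y,\,ya(m)a(z')) = F(z',m) \quad \text{for all } y \in Y \text{ and } z' \neq m, \]
so $f$ is invariant under $A$. Exchanging the roles of $x_0$ and $x_2$, we see that $f$ is also invariant under the group $A_{x_1x_2}$ of this frame. These two groups generate $G$. By hypothesis and Lemma \ref{pairs} iv), $a(m)a(z)$ agrees at $o$ with a conjugate of $a(m) = a(m)a(e)$ in $G$. The claim follows.
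\end{claimproof}

\begin{claim}\label{same_value}
If $[a(m),b(m')] \neq 1$, then $F(e,m) = F(e,m')$.
\end{claim}

\begin{claimproof}
Let $k = [a(m),b(m')]$, and choose $o \in Y$ with $ok \neq o$. By Lemma \ref{squares}, $k^2 = 1$. By (\ref{symmetry}), $k$ lies in the normal subgroup $[a(m),B] \cap [a(m'),B]$. Let $\alpha, \alpha' \in A$ be such that $h = b(m)\alpha^{-1}$ and $h' = b(m')\alpha'^{-1}$ fix $o$. The group $G/G'$ has exponent $2$, so $\langle h,h' \rangle$ acts on $G'$ as a $2$-group of order at most $4$. The conjugates of $k$ under $\langle h,h' \rangle$ thus generate a finite $2$-group $L$. The set $oL$ has even size, and $\langle h,h' \rangle$ acts on it as a $2$-group fixing $o$. So it fixes a second point of $oL$, which we write as $oa(z)$, with $z \neq e$.

Let $x_3 = F(e,m)$. By Claim \ref{invariance}, $F(z,m) = x_3$. So by Claim \ref{formula} the commutator $[a(z),b(m)]$ is equal to $b(z)a(z)d(z)$, which lies in the regular group $T_z$. On the other hand $h$ fixes $o$ and $oa(z)$, so
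\[ oa(z)b(m) = oa(z)\alpha = o\alpha a(z) = ob(m)a(z). \]
Hence this commutator has a fixed point, and it is trivial. By Claim \ref{formula}, $F(e,z) = F(e,m)$. In the same way $F(e,z) = F(e,m')$.
\end{claimproof}

Suppose now that $[a(m),b(m')] \neq 1$. Then $e$, $m$, $m'$ are distinct, and $F(e,m) = F(e,m')$. When $m$ is taken as horizontal, the commutator corresponding to the pair $(e,m')$ is
\[ [a(m),b(m)b(m')] = [a(m),b(m')] \neq 1. \]
So Claim \ref{same_value} also gives $F(m,e) = F(m,m')$. Let $x_3$ be the common value. By Claim \ref{formula},
\[ a(m')b(m') = d(m') = a(m')b(m')[a(m'),b(m)], \]
which by (\ref{symmetry}) is a contradiction.
\end{proof}

\begin{theorem}\label{main}
An affine plane is a Thomsen plane if and only if it is a translation plane. That is, the little theorems of Pappus and of Desargues are equivalent.
\end{theorem}

\begin{proof}
It is classical that translation planes are Thomsen planes. The converse is given by Lemmas \ref{odd_case} and \ref{even_case}.
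\end{proof}

The conclusion of Theorem \ref{webs} says that the web formed by any three parallel classes comes from an abelian group. This is a dual form of little Pappus. In the present section we have used both forms, and we do not know whether the dual one suffices.

\begin{oproblem}
Suppose that in an affine plane the group $T_t$ is abelian for every frame and every $t$. Must the plane be a translation plane?
\end{oproblem}

\end{document}
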